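\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\acts}{\curvearrowright}
\newcommand{\bs}{\backslash}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[Lamp size and measure equivalence]{Lamp size and the measure equivalence of wreath products}
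\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any countably infinite group. We show that $B\wr\Gamma$ and $C\wr\Gamma$ are orbit equivalent whenever $B$ and $C$ are infinite and $B\times\mathbf{Z}$ is measure equivalent to $C\times\mathbf{Z}$. For infinite lamp groups, this removes the splitting hypothesis from a theorem of Tucker-Drob and Wr\'obel. For finite lamp groups the hypothesis cannot be removed: if $\Gamma$ is the right-angled Artin group on a path with four vertices, then no two of the groups $\mathbf{C}_n\wr\Gamma$, $n\geq 2$, are measure equivalent. This answers a question of the same authors. We also show that a failure of Kaplansky's direct finiteness can take the place of a splitting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \textbf{coupling} of countable groups $G$ and $H$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with a measure preserving action of $G\times H$ in which each factor has a fundamental domain of finite measure. Its \textbf{index} is $m(H\bs\Omega)/m(G\bs\Omega)$. The groups are \textbf{measure equivalent} if they have a coupling. They are \textbf{orbit equivalent} if they have an ergodic coupling of index $1$, or equivalently, free ergodic probability measure preserving (p.m.p.) actions with the same orbits \cite{Furman}.

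We study what these relations remember about the \textbf{lamp group} $B$ of a \textbf{wreath product} $B\wr\Gamma=(\bigoplus_\Gamma B)\rtimes\Gamma$. Results of Sako \cite{Sako} and of Chifan, Popa, and Sizemore \cite{CPS} often recover the measure equivalence class of $\Gamma$. The lamp group can be much harder to see. Tucker-Drob and Wr\'obel \cite[Theorem 1.3]{TW} proved that $B\wr\Gamma$ and $C\wr\Gamma$ are orbit equivalent whenever $B$ and $C$ are nontrivial, $B\times\Z$ is measure equivalent to $C\times\Z$, and $\Gamma$ admits an \textbf{essential measurable splitting}. The last condition asks for a free p.m.p.\ action whose orbit equivalence relation is a free product in an essential way. For nonamenable $\Gamma$ it forces $\beta_1^{(2)}(\Gamma)>0$ \cite{AG}, so it excludes property (T) groups and nonamenable products of infinite groups. We determine exactly for which pairs $B,C$ it can be dropped.

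\subsection{Anti-rigidity without splittings}
For infinite lamp groups, it is enough that $\Gamma$ be infinite.

\begin{thm}[see \S\ref{sec:fixed}]\label{thm:infinite}
Let $\Gamma$, $B$, and $C$ be countably infinite groups. If $B\times\Z$ is measure equivalent to $C\times\Z$, then $B\wr\Gamma$ is orbit equivalent to $C\wr\Gamma$.
\end{thm}

For example, $\mathbf{F}_2\wr\Gamma$, $\mathbf{F}_3\wr\Gamma$, and $(\mathbf{F}_2\times\Z)\wr\Gamma$ are orbit equivalent for $\Gamma=\mathrm{SL}_3(\Z)$. The proof is a short Eilenberg swindle in the groupoid framework of \cite{DKLT,TW}. One can split off any finite number of bits from an infinite lamp. We let this number be a nonintegrable function of an auxiliary action of $\Gamma$, and then redistribute the bits so that every site receives infinitely many.

A finite lamp has no such reserve, but a one-sided inverse in a group algebra can create one. Recall that a ring is \textbf{directly finite} if $ab=1$ implies $ba=1$.

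\begin{thm}[see \S\ref{sec:fixed}]\label{thm:kaplansky}
Suppose that the countable group $\Gamma$ has a subgroup $\Delta$ of infinite index such that $K[\Delta]$ is not directly finite for some finite field $K$. Then the conclusion of Theorem \ref{thm:infinite} holds for all nontrivial countable groups $B$ and $C$ with $B\times\Z$ measure equivalent to $C\times\Z$.
\end{thm}

Such groups $\Delta$ are constructed in recent preprints of OpenAI \cite{OAI1,OAI2}, which we use only as a source of examples. Theorem \ref{thm:kaplansky} applies to every countable group containing $\Delta\times\Z$, and some of these have property (T) by \cite{Olshanskii}. Thus a splitting is not necessary for the full conclusion of \cite[Theorem 1.3]{TW}. A connection between direct finiteness and entropy appears earlier in work of Seward \cite{Seward}.

\subsection{Rigidity}
Let $\mathbf{C}_n$ be the cyclic group of order $n$. Tucker-Drob and Wr\'obel left open whether $\mathbf{C}_2\wr\Gamma$ and $\mathbf{C}_3\wr\Gamma$ can ever fail to be measure equivalent \cite[\S1.2]{TW}. For certain $\Gamma$ they used sofic entropy to distinguish the two specific actions on $2^\Gamma$ and $3^\Gamma$. To distinguish the groups one must handle all actions, including those in which $\Gamma$ has infinite entropy. We do this for the right-angled Artin group
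\[
\Gamma_0=\langle s_0,s_1,s_2,s_3\mid [s_0,s_1],[s_1,s_2],[s_2,s_3]\rangle ,
\]
and obtain a sharp form of Theorem \ref{thm:infinite}.

\begin{thm}[see \S\ref{sec:index}]\label{thm:sharp}
Let $B$ and $C$ be nontrivial countable groups such that $B\times\Z$ is measure equivalent to $C\times\Z$. The following are equivalent.
\begin{enumerate}
\item $B\wr\Gamma$ and $C\wr\Gamma$ are orbit equivalent for every countably infinite group $\Gamma$.
\item $B\wr\Gamma_0$ and $C\wr\Gamma_0$ are measure equivalent.
\item $B$ and $C$ have the same cardinality.
\end{enumerate}
In particular, no two of the groups $\Z\wr\Gamma_0$ and $\mathbf{C}_n\wr\Gamma_0$, $n\geq2$, are measure equivalent.
\end{thm}

This rests on the following classification, and on the fact that $\Gamma_0$ has no self-coupling of index other than $1$. A subgroup $N\leq\Gamma$ is \textbf{co-amenable} if the action of $\Gamma$ on $N\bs\Gamma$ has F\o lner sets.

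\begin{thm}[see Theorems \ref{thm:varying} and \ref{thm:necessary}]\label{thm:classification}
Let $\Gamma$ and $\Lambda$ be finitely generated, torsion-free, acylindrically hyperbolic groups with vanishing first $\ell^2$-Betti number. Assume that $\Gamma$ has a co-amenable free subgroup. Let $B$ be a nontrivial finite group and $C$ a nontrivial countable amenable group.

Then $B\wr\Gamma$ and $C\wr\Lambda$ have an ergodic coupling of index $\alpha$ if and only if $\Gamma$ and $\Lambda$ have an ergodic coupling of index $\alpha$ and $|C|=|B|^\alpha$.
\end{thm}

Besides $\Gamma_0$, the hypotheses cover the fundamental group $\Gamma$ of any closed hyperbolic $3$-manifold, by virtual fibering \cite{Agol}. For these $\Gamma$, no two of the groups $\mathbf{C}_n\wr\Gamma$, $n\geq 2$, are orbit equivalent.

To prove necessity, we first arrange that the two wreath kernels have the same orbits, in a way that is compatible with the wreath complements. This step is in the spirit of \cite{MS,CPS,Sako}. We then measure the sizes of the intersections of orbits of their finite subgroups. These sizes define a $\Gamma$-invariant polymatroid with two bases, and we compare the bases by adapting Bowen's $f$-invariant \cite{Bowen}. No integrability of the coupling is assumed.

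We do not characterize the groups $\Gamma$ for which $\mathbf{C}_2\wr\Gamma$ and $\mathbf{C}_3\wr\Gamma$ are measure equivalent. In particular, we do not decide the cases $\mathbf{F}_2\times\mathbf{F}_2$ and $\mathrm{SL}_3(\Z)$.

\section{Preliminaries}

All maps are measurable, all equivalence relations have countable classes, and null sets are discarded without comment.

\subsection{Couplings}\label{sec:couplings}
Let $(\Omega,m)$ be a coupling of infinite groups $G$ and $H$. If $L\leq G\times H$ has a fundamental domain in an $L$-invariant set $E\subseteq\Omega$, we write $m(L\bs E)$ for its measure. Measure equivalent groups have an ergodic coupling, and both measure equivalence and orbit equivalence are transitive. An ergodic coupling of index $\alpha\geq1$ exists if and only if $G$ has a free ergodic p.m.p.\ action whose orbit equivalence relation, restricted to a set of measure $1/\alpha$, is generated by a free action of $H$ \cite{Furman}.

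Taking the product of an ergodic coupling with a Bernoulli shift of $G$ preserves ergodicity and the index. We may therefore assume, when convenient, that $G\times H$ acts freely.

\subsection{Lamp systems}\label{sec:systems}
The \textbf{direct sum} $\bigoplus_i\B_i$ of countably many p.m.p.\ equivalence relations lives on the product of their spaces. Two points are related if they are related in every coordinate and equal in all but finitely many. Let $\I_n$ be the full relation on $n$ points, and let $\E$ be the ergodic aperiodic hyperfinite p.m.p.\ relation. By Dye's theorem, $\E$ is isomorphic to $\E\oplus\E$, to $\bigoplus_\N\I_n$ for $n\geq2$, and to each of its own restrictions to a set of positive measure.

Fix a free ergodic p.m.p.\ action $\Gamma\acts(X,\mu)$ of an infinite group, with orbit equivalence relation $\R$. A \textbf{lamp system} $\sL$ is a measurable bundle $(\sL_x)_{x\in X}$ of p.m.p.\ equivalence relations, with an action of $\R$ by isomorphisms between the fibers. These are special cases of the bundles in \cite[\S4]{TW}. An \textbf{isomorphism} of lamp systems is an $\R$-equivariant family of isomorphisms $\sL_x\to\sL'_x$. In our examples $\sL_x$ depends only on the orbit $[x]$, and $\R$ acts by identity maps. A construction that depends only on $[x]$ is then automatically equivariant.

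We write $\R\ltimes\sL$ for the relation on the total space generated by the fibers and the action of $\R$. Countable direct sums of lamp systems are taken fiberwise; they may be reordered and regrouped freely. We write $\sL\preceq\sL'$ if $\sL'\cong\sL\oplus\sM$ for some $\sM$.

Let $\B$ be a p.m.p.\ equivalence relation and let $W\subseteq X\times\N$. Put $W_x=W\cap([x]\times\N)$, and let $\sL(W,\B)$ be the lamp system with fibers $\bigoplus_{W_x}\B$. We regard $X$ as a subset of $X\times\N$. By ergodicity, two subsets of $X\times\N$ with the same measure $t\in[0,\infty]$ are related by a bijection that preserves the orbit of the first coordinate. Hence $\sL(W,\B)$ depends up to isomorphism only on $t$ and $\B$, and we denote it by $t\cdot\B$. Directly from the definition, for countable sums and for $1\leq k\leq\infty$,
\begin{equation}\label{eq:rules}
\Big(\sum_i t_i\Big)\cdot\B\cong\bigoplus_i t_i\cdot\B,\qquad
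t\cdot\bigoplus_i\B_i\cong\bigoplus_i t\cdot\B_i,\qquad
t\cdot\B^{\oplus k}\cong(kt)\cdot\B .
\end{equation}
In particular, $\infty\cdot\I_n\cong1\cdot\E$ for every $n\geq2$.

\begin{lemma}[cf.\ {\cite[Proposition 7.1]{DKLT}}]\label{lem:dictionary}
Let $\B$ and $\mathcal C$ be the orbit equivalence relations of free ergodic p.m.p.\ actions of $B$ and $C$. Let $U\subseteq X$ have measure $t>0$, and suppose that $\R|_U$ is generated by a free action of $\Lambda$. If $1\cdot\B\cong t\cdot\mathcal C$, then $B\wr\Gamma$ and $C\wr\Lambda$ have an ergodic coupling of index $1/t$.
\end{lemma}

\begin{proof}
Let $Z$ be the space of $\mathcal C$. For $x\in U$, the bijection $\lambda\mapsto\lambda^{-1}x$ identifies $Z^{U_x}$ with $Z^\Lambda$. This turns the part of $\R\ltimes\sL(U,\mathcal C)$ lying over $U$ into the orbit equivalence relation of the free ergodic action $C\wr\Lambda\acts U\times Z^\Lambda$. In the same way, $\R\ltimes\sL(X,\B)$ is generated by a free ergodic action of $B\wr\Gamma$. The two semidirect products are isomorphic by assumption.
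\end{proof}

\section{Isomorphisms of lamp systems}

We keep the notation of \S\ref{sec:systems}.

\subsection{Infinite lamps}

\begin{lemma}\label{lem:absorb}
If $\B$ is ergodic and aperiodic, then $1\cdot\E\preceq1\cdot\B$.
\end{lemma}

\begin{proof}
For $j\geq1$, let $\B_j$ be the restriction of $\B$ to a set of measure $2^{-2^j}$. By ergodicity, $\B\cong\B_j\oplus\I_2^{\oplus2^j}$. Now \eqref{eq:rules} gives
\[
1\cdot\B\cong\bigoplus_{j\geq1}2^{-j}\cdot\B
\cong\bigoplus_{j\geq1}\big(2^{-j}\cdot\B_j\oplus1\cdot\I_2\big)
\cong\Big(\bigoplus_{j\geq1}2^{-j}\cdot\B_j\Big)\oplus\infty\cdot\I_2 .\qedhere
\]
\end{proof}

\subsection{Finite lamps}
The next two results say that $t\cdot\I_n$ is determined by its entropy $t\log n$. Codings of this kind go back to Hamachi and Keane \cite{HK}, and Nicoara and Popa \cite{NP} recently proved an isomorphism theorem for all Connes--St\o rmer shifts; see especially \cite[\S3]{NP}. We give short proofs of the versions we need. The first uses Meshalkin's bracket matching \cite{Meshalkin}.

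\begin{lemma}\label{lem:matching}
Let $p,q\geq2$ be integers and let $0<s,t<\infty$. If $s\log p<t\log q$, then $s\cdot\I_p\preceq t\cdot\I_q$.
\end{lemma}

\begin{proof}
Choose $\theta$ with $s/t<\theta<\log q/\log p$. Let $k$ be large and put $j=\lfloor\theta k\rfloor$. By \eqref{eq:rules}, we may replace $(s,p)$ by $(s/j,p^j)$ and $(t,q)$ by $(t/k,q^k)$. So we may assume that $t\leq1$ and $s/t<1-p/q$.

Identify a subset of the alphabet of size $q$ with $\{1,\dots,p\}\times\{1,\dots,\lfloor q/p\rfloor\}$, and call its symbols good. Choose $D\subseteq U\subseteq X$ of measures $s$ and $t$, and an ergodic transformation $T$ in the full group of $\R|_U$ \cite[Theorem 3.5]{Kechris}. Let $y$ be a configuration in a fiber of $\sL(U,\I_q)$. We work on each $T$-orbit separately, and identify it with $\Z$. Define a walk, up to an additive constant, by
\[
S_i-S_{i-1}=1_D(i)-1_{\{y_i\text{ is good}\}} .
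\]
Good symbols have probability greater than $s/t$. By the ergodic theorem, almost surely $S_i\to-\infty$ as $i\to+\infty$ and $S_i\to+\infty$ as $i\to-\infty$. We restrict to configurations with this property on every $T$-orbit. The property depends only on the set of good sites, and is unaffected by finite changes.

For $i\in D$, let $\sigma(i)$ be the least $l\geq i$ with $S_l\leq S_{i-1}$. Then $\sigma$ is an injection of $D$ into the good sites. Let $z_i$ be the first coordinate of $y_{\sigma(i)}$. Let $y'$ be obtained from $y$ by resetting all these first coordinates to $1$. Since $y$ and $y'$ have the same good sites, $y\mapsto(z,y')$ is a bijection onto $\{1,\dots,p\}^{D_x}\times Y'_x$, where $Y'_x$ is the set of all the $y'$. Conditioning on the good sites shows that $z$ is uniformly distributed and independent of $y'$.

Suppose that the set of good sites is changed only within $[l,r]$. Then $\sigma(i)$ is unchanged if $i>r$ or $\sigma(i)<l$. If $i<l\leq\sigma(i)$, then $S_{i-1}<S_{l-1}$, and this holds for only finitely many $i$. So $\sigma$ changes at only finitely many points. It follows that two configurations $y$ differ in finitely many places if and only if the corresponding pairs $(z,y')$ do. Equip $Y'_x$ with the law of $y'$ and the relation of differing in finitely many places. We have exhibited $\sL(U,\I_q)$ as the direct sum of $\sL(D,\I_p)$ and this bundle, whose relations are in particular measure preserving.
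\end{proof}

\begin{prop}\label{prop:entropy}
If $s\log p=t\log q$, with $p,q,s,t$ as above, then $s\cdot\I_p\cong t\cdot\I_q$.
\end{prop}

\begin{proof}
Fix $\tau>0$, and put $\sP_r=(r\tau/\log p)\cdot\I_p$ and $\sQ_r=(r\tau/\log q)\cdot\I_q$. Both families are countably additive in $r$. By Lemma \ref{lem:matching}, $\sP_r\preceq\sQ_{r'}$ and $\sQ_r\preceq\sP_{r'}$ whenever $r<r'$. For finite $k$, replacing one summand at a time shows that
\begin{equation}\label{eq:catalyst}
\sL\oplus\sM\cong\sL'\oplus\sM\quad\Longrightarrow\quad\sL^{\oplus k}\oplus\sM\cong(\sL')^{\oplus k}\oplus\sM ,
\end{equation}
and likewise with $\preceq$ in place of $\cong$.

Put $\sM_0=\sQ_1$. For $j\geq1$, let $\sM_j$ be a complement of $\sP_{2^{-j}-4^{-j}}$ in $\sQ_{2^{-j}}$. Then $\sM_j\oplus\sP_{2^{-j}}\cong\sQ_{2^{-j}}\oplus\sP_{4^{-j}}$ for all $j\geq0$. Comparing this with two copies of the same isomorphism for $j+1$, and using $\sQ_{2^{-j}}\preceq\sP_{2^{-j}+4^{-j}}$, we get
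\begin{align*}
\sM_j\oplus\sP_{2^{-j}}&\cong\big(\sM_{j+1}^{\oplus2}\oplus\sP_{4^{-j}/2}\big)\oplus\sP_{2^{-j}},\\
\sM_j\oplus\sP_{2^{-j}}&\preceq\sP_{2\cdot4^{-j}}\oplus\sP_{2^{-j}} .
\end{align*}
Put $\sN_j=\sM_j^{\oplus2^j}$ and $\sN=\bigoplus_{j\geq1}\sN_j$. By \eqref{eq:catalyst} with $k=2^j$,
\[
\sN_j\oplus\sP_{2^{-j}}\cong\sN_{j+1}\oplus\sP_{2^{-j-1}}\oplus\sP_{2^{-j}},\qquad\sN_j\preceq\sP_{3\cdot2^{-j}} .
\]
Summing the first relation over $j\geq0$ gives $\sQ_1\oplus\sN\oplus\sP_2\cong\sP_1\oplus\sN\oplus\sP_2$. Summing the second over $j\geq1$ gives $\sN\preceq\sP_3$. Hence $\sQ_1\oplus\sP_5\cong\sP_1\oplus\sP_5$, and \eqref{eq:catalyst} yields $\sQ_5\oplus\sP_5\cong\sP_{10}$. By symmetry $\sQ_5\oplus\sP_5\cong\sQ_{10}$ as well. Now take $10\tau=s\log p$.
\end{proof}

\subsection{One-sided inverses}

\begin{lemma}\label{lem:onesided}
Let $K$ be a field with $q$ elements, and let $\Delta\leq\Gamma$ be such that $K[\Delta]$ is not directly finite. Assume that $X$ has $\Delta$-invariant subsets of every measure in $(0,1]$. Then $1\cdot\E\preceq1\cdot\I_n$ for every $n\geq2$.
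\end{lemma}

\begin{proof}
We first show that $1\cdot\I_q\preceq t\cdot\I_q$ for every $t\in(0,1]$. Let $U$ be a $\Delta$-invariant set of measure $t$. The ring $K[\Delta]$ acts on $K^{U_x}$ by $(\delta y)(u)=y(\delta^{-1}u)$.

Choose $a,b\in K[\Delta]$ with $ab=1$ and $c\coloneqq1-ba\neq0$. Then $c^2=c$ and $ac=cb=0$. So $ca^ib^jc$ equals $c$ if $i=j$, and is zero otherwise. Let $F$ be the support of $c$, and fix $\delta\in F$. Choose $D\subseteq U$ of positive measure such that the sets $F^{-1}u$, $u\in D$, are pairwise disjoint. For $z\in K^{D_x}$, let $\iota z\in K^{U_x}$ take the value $c_\delta^{-1}z(u)$ at $\delta^{-1}u$ for $u\in D_x$, and vanish elsewhere. Then $(c\,\iota z)|_{D_x}=z$.

Fix $k$ with $k\mu(D)\geq1$, and define linear maps between $K^{U_x}$ and $(K^{D_x})^k$ by
\[
Py=\big((ca^iy)|_{D_x}\big)_{0\leq i<k},\qquad Qz=\sum_{0\leq j<k}b^jc\,\iota z_j .
\]
They are continuous, they send finitely supported vectors to finitely supported vectors, and $PQ$ is the identity. Therefore $y\mapsto(Py,y-QPy)$ is an isomorphism of compact groups from $K^{U_x}$ to $(K^{D_x})^k\times\ker P$ that matches up the finitely supported vectors. It preserves Haar measure, so $1\cdot\I_q\preceq(k\mu(D))\cdot\I_q\preceq t\cdot\I_q$.

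It follows that $t\cdot\I_q\cong\bigoplus_{j\geq1}(2^{-j}t)\cdot\I_q$ has $\infty\cdot\I_q\cong1\cdot\E$ as a summand. Finally, $t\cdot\I_q\preceq1\cdot\I_n$ for small $t$, by Lemma \ref{lem:matching}.
\end{proof}

\section{Couplings of wreath products}

\subsection{A common wreath complement}\label{sec:fixed}
Since $\E\oplus\E\cong\E$, we have
\begin{equation}\label{eq:absorb}
1\cdot\E\preceq1\cdot\B\quad\Longrightarrow\quad1\cdot\B\cong1\cdot(\B\oplus\E).
\end{equation}
If $\B$ comes from a free ergodic action of $B$, then $\B\oplus\E$ comes from one of $B\times\Z$.

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Fix any free ergodic p.m.p.\ action of $\Gamma$. By Lemma \ref{lem:absorb}, \eqref{eq:absorb}, and Lemma \ref{lem:dictionary}, the group $B\wr\Gamma$ is orbit equivalent to $(B\times\Z)\wr\Gamma$. The same holds for $C$.

The groups $B\times\Z$ and $C\times\Z$ have free ergodic actions whose relations $\B$ and $\mathcal C$ have isomorphic restrictions to sets of positive measure. The relation $\B\oplus\E$ is isomorphic to all such restrictions of itself, because $\E$ is, and likewise for $\mathcal C\oplus\E$. Hence $\B\oplus\E\cong\mathcal C\oplus\E$. Lemma \ref{lem:absorb} and \eqref{eq:absorb} now give $1\cdot\B\cong1\cdot\mathcal C$. So $(B\times\Z)\wr\Gamma$ is orbit equivalent to $(C\times\Z)\wr\Gamma$.
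\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kaplansky}]
The shift action on $X=[0,1]^{\Gamma/\Delta}\times[0,1]^\Gamma$ is free, and it is ergodic because $\Delta$ has infinite index. The coordinate at the coset $\Delta$ is $\Delta$-invariant, so Lemma \ref{lem:onesided} applies. By \eqref{eq:absorb} and Lemma \ref{lem:dictionary}, $B\wr\Gamma$ is orbit equivalent to $(B\times\Z)\wr\Gamma$ for every nontrivial finite $B$. We may thus assume that both lamp groups are infinite, and apply Theorem \ref{thm:infinite}.
\end{proof}

\subsection{Different wreath complements}
The following gives sufficiency in Theorem \ref{thm:classification}. It is a counterpart of \cite[Theorem 1.4]{TW} for finite lamp groups.

\begin{thm}\label{thm:varying}
Let $\Gamma$ and $\Lambda$ be countably infinite groups with an ergodic coupling of index $\alpha$. If $B$ and $C$ are nontrivial finite groups with $|C|=|B|^\alpha$, then $B\wr\Gamma$ and $C\wr\Lambda$ have an ergodic coupling of index $\alpha$.
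\end{thm}

\begin{proof}
By symmetry we may assume $\alpha\geq1$. Choose a free ergodic action $\Gamma\acts X$ and a set $U$ of measure $1/\alpha$ such that $\R|_U$ is generated by a free action of $\Lambda$. Proposition \ref{prop:entropy} gives $1\cdot\I_{|B|}\cong(1/\alpha)\cdot\I_{|C|}$, and Lemma \ref{lem:dictionary} applies.
\end{proof}

\section{Invariant polymatroids}

A \textbf{polymatroid} on a countable set $E$ is a nondecreasing submodular real function $\rho$ on the finite subsets of $E$ with $\rho(\varnothing)=0$. For finite $P\subseteq E$ and arbitrary $Q\subseteq E$, put
\[
\rho(P\mid Q)=\inf\{\rho(P\cup F)-\rho(F):F\subseteq Q\text{ finite}\}.
\]
By submodularity, the difference on the right is nonincreasing in $F$. A set $E_0\subseteq E$ is a \textbf{basis} if $\rho$ is additive on the finite subsets of $E_0$ and $\rho(p\mid E_0)=0$ for all $p\in E$. If $Q$ is contained in a basis $E_0$, then $\rho(\,\cdot\mid Q)$ is a polymatroid with basis $E_0\setminus Q$, and it agrees with $\rho$ on that basis.

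The quantity $f$ in the next proof is modeled on Bowen's $f$-invariant \cite{Bowen}; see \cite{ST} for another connection between that invariant and polymatroids. The class of groups should be compared with the stable finiteness theorem for free-by-amenable groups \cite{AOP}.

\begin{prop}\label{prop:polymatroid}
Let $\Gamma$ be a countable group with a co-amenable free subgroup. Let $\rho$ be a $\Gamma$-invariant polymatroid on the disjoint union of two countable free $\Gamma$-sets $E_0$ and $E_1$. If $E_0$ is a basis, then
\begin{equation}\label{eq:polymatroid}
\sum_{a\in\Gamma\bs E_0}\big(\rho(a)-\rho(a\mid E_1)\big)\leq\sum_{b\in\Gamma\bs E_1}\rho(b).
\end{equation}
In particular, if $E_1$ is also a basis, then $\sum_{a\in\Gamma\bs E_0}\rho(a)=\sum_{b\in\Gamma\bs E_1}\rho(b)$.
\end{prop}

\begin{proof}
Assume first that $\Gamma$ is free and has finitely many orbits on $E=E_0\sqcup E_1$. Let $T$ be a Cayley tree of $\Gamma$. Suppose that each $p\in E$ is equivariantly assigned a nonempty finite subtree $T_p$. For a vertex or edge $\sigma$ of $T$, the set $E(\sigma)=\{p:\sigma\in T_p\}$ is finite, and it is empty outside finitely many orbits. Put
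\[
f=\sum_v\rho(E(v))-\sum_e\rho(E(e)),
\]
where the sums run over orbit representatives of vertices and edges.

Given a $\Gamma$-invariant linear order on $E$, let $r(p,\sigma)=\rho(p\mid\{q\in E(\sigma):q<p\})$. Then $\rho(E(\sigma))=\sum_{p\in E(\sigma)}r(p,\sigma)$. Since both actions are free, regrouping gives
\[
f=\sum_{p\in\Gamma\bs E}c(p),\qquad c(p)=\sum_{v\in T_p}r(p,v)-\sum_{e\in T_p}r(p,e).
\]
If $v$ is an endpoint of $e$, then $E(e)\subseteq E(v)$, so $r(p,v)\leq r(p,e)$. Root $T_p$ at any vertex, and pair each other vertex with the edge toward the root. This shows that
\begin{equation}\label{eq:root}
c(p)\leq r(p,v)\quad\text{for every vertex }v\in T_p .
\end{equation}

We now choose the subtrees. Fix $\epsilon>0$ and an equivariant choice of vertices $v_a$, $a\in E_0$. First take the $T_b$, $b\in E_1$, so large that
\[
\rho(a\mid E_1\cap E(v_a))\leq\rho(a\mid E_1)+\epsilon\qquad(a\in E_0).
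\]
Then, using that $E_0$ is a basis, take the $T_a\ni v_a$, $a\in E_0$, so large that
\[
\sum_{e\in T_b}\rho(b\mid E_0\cap E(e))\leq\epsilon\qquad(b\in E_1).
\]
Each step imposes finitely many conditions modulo $\Gamma$.

Free groups are left-orderable, so there are invariant linear orders on $E$ in which either one of $E_0,E_1$ precedes the other. When $E_1$ comes first, \eqref{eq:root} gives $c(b)\leq\rho(b)$ and $c(a)\leq\rho(a\mid E_1)+\epsilon$. When $E_0$ comes first, $c(b)\geq-\epsilon$. In this second order we also have $r(a,\sigma)=\rho(a)$ for all $\sigma\in T_a$, and so $c(a)=\rho(a)$ because $T_a$ is a tree. Since $f$ does not depend on the order, letting $\epsilon\to0$ proves \eqref{eq:polymatroid}.

In general, let $N\leq\Gamma$ be free and co-amenable. Fix $\epsilon>0$ and a finite set $R_0\subseteq E_0$ meeting each orbit at most once. Choose a finite set $R_1\subseteq E_1$ meeting each orbit at most once, and a finite set $K\subseteq\Gamma$, such that $\rho(a\mid KR_1)\leq\rho(a\mid E_1)+\epsilon$ for $a\in R_0$. There is a union $\Phi$ of $n\geq1$ cosets $N\gamma$ such that $\Phi K$ consists of at most $(1+\epsilon)n$ cosets. Apply the first case to $N$ and the polymatroid $\rho(\,\cdot\mid E_0\setminus\Phi R_0)$ on $\Phi R_0\sqcup\Phi KR_1$. We obtain
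\[
n\sum_{a\in R_0}\big(\rho(a)-\rho(a\mid E_1)-\epsilon\big)\leq(1+\epsilon)\,n\sum_{b\in\Gamma\bs E_1}\rho(b).
\]
Divide by $n$, let $\epsilon\to0$, and enlarge $R_0$.
\end{proof}

\section{Rigidity}

\subsection{Preliminary lemmas}
The first lemma follows Monod and Shalom's argument for quotients by amenable radicals \cite{MS}. It uses three facts about bounded cohomology with separable unitary coefficients.
\begin{itemize}
\item If $\Lambda$ is acylindrically hyperbolic, then $H_b^2(\Lambda,\ell^2\Lambda)\neq0$ \cite{HO,Osin}.
\item If $A\triangleleft G$ is amenable, then $H_b^2(G,\pi)\cong H_b^2(G/A,\pi^A)$ \cite[\S7.5]{Monod}.
\item Induction through a coupling is injective on $H_b^2$ \cite[Theorem 4.4]{MS}.
\end{itemize}

\begin{lemma}\label{lem:radical}
Let $\Omega$ be a coupling of $G$ and $H$. Let $A\triangleleft G$ and $A'\triangleleft H$ be amenable, and assume that $\Gamma=G/A$ and $\Lambda=H/A'$ are torsion-free and acylindrically hyperbolic. Then there are $A\times A'$-invariant maps $\varphi:\Omega\to\Gamma$ and $\psi:\Omega\to\Lambda$ such that $\varphi$ is $G$-equivariant and $\psi$ is $H$-equivariant.
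\end{lemma}

\begin{proof}
We have $H_b^2(H,\ell^2\Lambda)\neq0$. The induced representation of $G$ is $L^2(A'\bs\Omega)$, so $H_b^2(G,L^2(A'\bs\Omega))\neq0$. Hence there is a nonzero $A$-invariant $f\in L^2(A'\bs\Omega)$.

The function $\lambda\mapsto|f(\lambda^{-1}\omega)|$ lies in $\ell^2\Lambda$, and is nonzero for $\omega$ in a nonnull $A\times H$-invariant set $\Omega_0$. Its maximizers form a nonempty finite subset of $\Lambda$, which depends $A$-invariantly and $H$-equivariantly on $\omega$. The torsion-free group $\Lambda$ acts freely on its nonempty finite subsets, so we can equivariantly select a point from each. This defines $\psi$ on $\Omega_0$. The maps $\psi\circ g^{-1}$ on the $A\times H$-invariant sets $g\Omega_0$ can be patched to define $\psi$ on $G\Omega_0$. The complement of $G\Omega_0$ is null or again a coupling, so we finish by exhaustion. The construction of $\varphi$ is symmetric.
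\end{proof}

\begin{remark}\label{rem:quotient}
On the $\sigma$-algebra of $A\times A'$-invariant sets, consider the measures $\nu(E)=m(A\bs E)$ and $\nu'(E)=m(A'\bs E)$. They are equivalent and $\Gamma\times\Lambda$-invariant. The sets $\{\varphi=e\}$ and $\{\psi=e\}$ are fundamental domains for $\Gamma$ and $\Lambda$, with
\[
\nu\{\varphi=e\}=m(G\bs\Omega),\qquad\nu'\{\psi=e\}=m(H\bs\Omega).
\]
In particular, both measures are $\sigma$-finite. Passing to a point realization, each nonnull set $\{d\nu/d\nu'\leq n\}$, with the measure $\nu$, is a coupling of $\Gamma$ and $\Lambda$.
\end{remark}

The next lemma extends the vanishing of first $\ell^2$-cohomology to cocycles that need not be integrable. Hilbert spaces are real.

\begin{lemma}\label{lem:cocycle}
Let $\Gamma$ be a finitely generated nonamenable group with $\beta_1^{(2)}(\Gamma)=0$. Let $\R$ be the orbit equivalence relation of a free p.m.p.\ action $\Gamma\acts(Y,\mu)$, and let $I$ be a countable set. Suppose that vectors $b(y,z)\in\ell^2([y]\times I)$ are given for $(y,z)\in\R$, with $b(x,y)+b(y,z)=b(x,z)$. Then $b(y,z)=\xi(y)-\xi(z)$ for some measurable choice of vectors $\xi(y)\in\ell^2([y]\times I)$.
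\end{lemma}

\begin{proof}
It suffices to find $\xi$ on some set $Z$ of positive measure. The cocycle identity then extends it to $\Gamma Z$, and we can exhaust $Y$.

Let $\Phi$ be the graph on $Y$ defined by a finite symmetric generating set $S$. Let $\Phi_n$ consist of the edges $(y,z)$ with $\|b(y,z)\|\leq n$. On each space $\ell^2([y]\times I)$, let $q_n$ be the projection onto the orthogonal complement of the values of $b$ on those edges of $[y]$ that are not in $\Phi_n$. These projections increase with $n$ and depend only on $[y]$. The space $\mathcal H=\int^\oplus\ell^2([y]\times I)\,d\mu(y)$ is a module over the von Neumann algebra of $\R$. Its submodule $(1-q_n)\mathcal H$ is generated by $|S|$ sections, namely the normalized vectors $b(y,sy)$ on the sets $\{y:\|b(y,sy)\|>n\}$. Its von Neumann dimension is thus at most the sum of the measures of these sets, which tends to $0$. So $q_n\to1$ strongly on almost every orbit.

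The representation $(\gamma\xi)(y)=\xi(\gamma^{-1}y)$ on $\mathcal H$ is a multiple of the regular representation. Our assumptions give $H^1(\Gamma,\ell^2\Gamma)=0$ \cite{BV}. By nonamenability the coboundary map is bounded below, so also $H^1(\Gamma,\mathcal H)=0$. The cocycle $q_nb$ is bounded on $\Phi$. Hence there is $\xi_n\in\mathcal H$ with
\[
q_nb(y,z)=\xi_n(y)-\xi_n(z).
\]

Since $\R$ is nonamenable, some $\Phi_N$ generates a nonamenable relation. By Kaimanovich's isoperimetric criterion \cite{Kaimanovich}, there are $\kappa>0$ and a set $Z$ of positive measure such that every component of $\Phi_N|_Z$ has isoperimetric constant at least $\kappa$. By Cheeger's inequality, there is a constant $M$ with
\[
\sum_{y\in Z\cap[z]}|g(y)|^2\leq M\sum_{(y,y')\in\Phi_N|_{Z\cap[z]}}|g(y)-g(y')|^2\qquad(g\in\ell^2[z]).
\]
Apply this to $g(y)=\xi_n(y)(z,i)$, sum over $i\in I$, and integrate over $z$. By mass transport,
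\[
\int_Z\|\xi_n(y)\|^2\,d\mu(y)\leq M|S|N^2\qquad\text{for all }n .
\]
Some sequence of convex combinations of tails of $(\xi_n)$ therefore converges almost everywhere on $Z$. Since $q_nb\to b$ pointwise, the limit is the required $\xi$.
\end{proof}

\subsection{Recovering the size of the lamp group}
In this subsection $\Gamma$ and $\Lambda$ are as in Theorem \ref{thm:classification}, and $B$ and $C$ are nontrivial countable amenable groups. Write
\[
A=\textstyle\bigoplus_\Gamma B,\qquad G=A\rtimes\Gamma,\qquad A'=\bigoplus_\Lambda C,\qquad H=A'\rtimes\Lambda .
\]
Given a coupling $\Omega$ of $G$ and $H$, let $\varphi$ and $\psi$ be as in Lemma \ref{lem:radical}.

\begin{prop}\label{prop:domain}
If $G\times H$ acts freely on $\Omega$, then there is a $\Gamma\times\Lambda$-invariant set $\Sigma\subseteq\Omega$ that is a fundamental domain for both $A$ and $A'$.
\end{prop}

\begin{proof}
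Let $H$ act on $I=\Lambda\times C$ by $\lambda(s,c)=(\lambda s,c)$ and $a'(s,c)=(s,a'_sc)$. The translates of $I_0=\Lambda\times\{e\}$ are the graphs of the elements of $A'$. Each differs from $I_0$ by a finite set, $A'$ permutes them simply transitively, and $\Lambda$ fixes $I_0$.

Let $Y$ be a fundamental domain for $H$. The group $\Gamma$ acts freely on $Y\cong H\bs\Omega$, with orbits $[\omega]\coloneqq Y\cap(\Gamma\times H)\omega$. Define $J_\omega:I\to[\omega]\times I$ by
\[
J_\omega(s,c)=\big(h\gamma^{-1}\omega,\ h(s,c)\big),
\]
where $\gamma=\varphi(s^{-1}\omega)$ and $h\in H$ is determined by $h\gamma^{-1}\omega\in Y$. This map is injective by freeness. The properties of $\varphi$ give $J_{\gamma\omega}=J_\omega$ and $J_{h\omega}\circ h=J_\omega$ for all $\gamma\in\Gamma$ and $h\in H$. Consequently, for $y,z\in Y$ in the same orbit,
\[
b(y,z)=1_{J_y(I_0)}-1_{J_z(I_0)}
\]
is finitely supported. Let $\xi$ be given by Lemma \ref{lem:cocycle}. The function $\theta=1_{J_y(I_0)}-\xi(y)$ on $[y]\times I$ depends only on $[y]$. Put
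\[
P_\omega=\{p\in I:\theta(J_\omega(p))>1/2\}.
\]
Then $P_{\gamma\omega}=P_\omega$ and $P_{h\omega}=hP_\omega$. Moreover, $P_\omega\triangle I_0$ is finite, because $\xi(y)$ is square summable.

Let $D_\omega$ be the finite set of $s\in\Lambda$ for which $P_\omega\cap(\{s\}\times C)$ is not a singleton. The map $\omega\mapsto\{\varphi(s^{-1}\omega):s\in D_\omega\}$ is $H$-invariant and $\Gamma$-equivariant. It pushes the finite measure on $H\bs\Omega$ to an invariant measure on the finite subsets of $\Gamma$, which must be concentrated on $\varnothing$. So $P_\omega$ is the graph of an element of $A'$. It follows that $\Sigma'=\{\omega:P_\omega=I_0\}$ is a $\Gamma\times\Lambda$-invariant fundamental domain for $A'$.

By symmetry there is a $\Gamma\times\Lambda$-invariant fundamental domain $\Sigma$ for $A$. The numbers $m(\Lambda\bs(\Sigma'\cap a\Sigma))$, $a\in A$, add up to $m(H\bs\Omega)<\infty$ and are constant on $\Gamma$-orbits in $A$. All these orbits except $\{e\}$ are infinite, so $\Sigma'\subseteq\Sigma$. By symmetry, $\Sigma=\Sigma'$.
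\end{proof}

\begin{thm}\label{thm:necessary}
Suppose that $B$ is finite and that $G$ and $H$ have an ergodic coupling of index $\alpha$. Then $|C|=|B|^\alpha$, and $\Gamma$ and $\Lambda$ have an ergodic coupling of index $\alpha$.
\end{thm}

\begin{proof}
If $C$ is infinite, we must reach a contradiction. In that case $C\wr\Lambda$ is orbit equivalent to $(\bigoplus_\N\mathbf{C}_2)\wr\Lambda$, by \cite{OW} and Lemma \ref{lem:dictionary}. So we may assume in all cases that $C=\bigoplus_IC_0$, where $C_0$ is finite and nontrivial, and $I$ is now a singleton or $\N$.

Let $\Omega$ be an ergodic coupling of index $\alpha$ on which $G\times H$ acts freely. Normalize so that $m(H\bs\Omega)=1$ and $m(G\bs\Omega)=1/\alpha$. Let $\Sigma$ be given by Proposition \ref{prop:domain}. In Remark \ref{rem:quotient} we then have $\nu(E)=m(E\cap\Sigma)=\nu'(E)$, which gives an ergodic coupling of $\Gamma$ and $\Lambda$ of index $\alpha$. It remains to compute $|C|$.

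The identifications of $\Sigma$ with $A'\bs\Omega$ and $A\bs\Omega$ give free measure preserving actions of $A$ and $A'$ on $\Sigma$, which we denote by $*$. They have the same orbits, namely the sets $\Sigma\cap(A\times A')\omega$. Call this orbit equivalence relation $\s$. The action of $A$ commutes with $\Lambda$ and is normalized by $\Gamma$ through the shift, and symmetrically for $A'$. The set $Y=\Sigma\cap\{\psi=e\}$ is an $\s$-invariant fundamental domain for $\Lambda$ in $\Sigma$, of measure $1$.

For a $\Lambda$-invariant subrelation $\T\subseteq\s$ with finite classes, put
\[
h(\T)=\int_Y\log|[\omega]_\T|\,dm(\omega).
\]
The integrand is $\Lambda$-invariant, so $h(\gamma\T)=h(\T)$ for $\gamma\in\Gamma$. If $\T_1,\T_2\subseteq\T$ are three such relations, then
\begin{equation}\label{eq:supermodular}
h(\T_1)+h(\T_2)\leq h(\T)+h(\T_1\cap\T_2).
\end{equation}
Indeed, give a $\T$-class $O$ the uniform measure. The average of $\log|[\omega]_{\T_i}|$ over $O$ is $\log|O|$ minus the Shannon entropy of the partition of $O$ into $\T_i$-classes. So \eqref{eq:supermodular} follows by integrating the subadditivity of entropy.

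For finite $D\subseteq\Gamma$, let $\s_D$ be the orbit equivalence relation of $\bigoplus_DB\leq A$ on $\Sigma$. Then $h(\s_D)=w|D|$, where $w=\log|B|$. To index the summands of $A'=\bigoplus_{\Lambda\times I}C_0$ by $\Gamma\times I$, we use $\varphi$. For finite $D'\subseteq\Gamma\times I$, let $A'_{D'}(\omega)$ be the subgroup of $A'$ supported on
\[
\{(\lambda,i):(\varphi(\lambda^{-1}\omega),i)\in D'\}.
\]
This subgroup is constant on $\s$-classes, so the sets $A'_{D'}(\omega)*\omega$ are the classes of a subrelation $\s'_{D'}$. For each $\gamma\in\Gamma$,
\[
\int_Y|\{\lambda:\varphi(\lambda^{-1}\omega)=\gamma\}|\,dm(\omega)=m(\Sigma\cap\{\varphi=\gamma\})=1/\alpha .
\]
Hence $\s'_{D'}$ has finite classes and $h(\s'_{D'})=w'|D'|$, where $w'=\alpha^{-1}\log|C_0|$.

The relations $\s_D$ and $\s'_{D'}$ are $\Lambda$-invariant. Each of the two families is $\Gamma$-equivariant, increases to $\s$, and respects intersections by freeness. By \eqref{eq:supermodular}, the function $u(D,D')=h(\s_D\cap\s'_{D'})$ is therefore supermodular in $D\sqcup D'$. It vanishes when $D$ or $D'$ is empty, and by monotone convergence
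\begin{equation}\label{eq:limits}
\lim_{D'\uparrow\Gamma\times I}u(D,D')=w|D|,\qquad\lim_{D\uparrow\Gamma}u(D,D')=w'|D'| .
\end{equation}
Define a $\Gamma$-invariant submodular function on the finite subsets of $\Gamma\sqcup(\Gamma\times I)$ by
\[
\rho(D\sqcup D')=w|D|+w'|D'|-u(D,D').
\]
Let $p$ be a point in one of the two parts, and let $F$ be a finite set not containing $p$. As $F$ is enlarged to exhaust the other part, the increment $\rho(F\cup\{p\})-\rho(F)$ is nonincreasing, and it tends to $0$ by \eqref{eq:limits}. This shows both that $\rho$ is nondecreasing and that the two parts, on each of which $\rho$ is additive, are bases. Proposition \ref{prop:polymatroid} gives $w=|I|w'$. Thus $I$ is a singleton and $\log|C|=\alpha\log|B|$.
\end{proof}

\subsection{Self-couplings of \texorpdfstring{$\Gamma_0$}{Gamma0}}\label{sec:index}
For $i=1,2$, put $Z_i=\langle s_i\rangle$ and
\[
V_i=\langle s_{i-1},s_i,s_{i+1}\rangle=Z_i\times\langle s_{i-1},s_{i+1}\rangle\cong\Z\times\mathbf{F}_2 .
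\]
Then $\Gamma_0=V_1*_{V_0}V_2$, where $V_0=Z_1\times Z_2$. Let $T$ be the Bass--Serre tree, with $v_i$ the vertex fixed by $V_i$. A cyclic free factor of $\mathbf{F}_2$ is malnormal, so a path of length $2$ centered at $v_i$ has pointwise stabilizer $Z_i$. Paths of length $3$ therefore have trivial pointwise stabilizer. In particular, $\Gamma_0$ is acylindrically hyperbolic \cite{Osin}.

The group $\Gamma_0$ is also an amalgam $\Z^2*_\Z\Z^2*_\Z\Z^2$. Hence it is torsion-free and $\beta_1^{(2)}(\Gamma_0)=0$. Its commutator subgroup acts freely on the tree of this second splitting, and so is free. Thus $\Gamma_0$ satisfies the hypotheses of Theorem \ref{thm:classification}.

The next statement is known for couplings that come from irreducible actions, by Horbez, Huang, and Ioana \cite{HHI}. Escalier and Horbez \cite{EH} prove its analogue for defining graphs without transvections or partial conjugations, a class that does not contain our path. We follow Kida's strategy of producing isomorphisms of Bass--Serre trees \cite{Kida}, using an argument of Adams \cite{Adams}, and then compare covolumes.

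\begin{prop}\label{prop:index}
Every ergodic coupling of $\Gamma_0$ with itself has index $1$.
\end{prop}

\begin{proof}
Let $(\Sigma,m)$ be an ergodic coupling of two copies $\Gamma$ and $\Gamma'$ of $\Gamma_0$. Primes denote objects attached to $\Gamma'$. For $K\leq\Gamma$, a \textbf{$K$-map} is a $K$-invariant, $\Gamma'$-equivariant map defined on a nonnull $K\times\Gamma'$-invariant subset of $\Sigma$. We need two observations.
\begin{enumerate}
\item[(i)] If $K$ is infinite, there is no $K$-map into $\Prob(Q)$ for a countable free $\Gamma'$-set $Q$.
\item[(ii)] If $K$ is nonamenable, there is no $K$-map into $\Prob(\mathrm{Edges}(T')\sqcup\partial T')$.
\end{enumerate}
For (i), we may take $Q=\Gamma'$. Evaluation at the identity then gives a nonzero $K$-invariant function in $L^1(\Sigma)$. This is impossible, since $K$ is infinite and has a fundamental domain.

For (ii), amenability of the edge stabilizers gives maps $\eta_k:\mathrm{Edges}(T')\to\Prob(\Gamma')$ with $\|\eta_k(\gamma'e)-\gamma'\eta_k(e)\|_1\to0$ for all $\gamma'$ and all edges $e$. Extend $\eta_k$ to each end by averaging over the first $n$ edges of the ray from $v'_1$. Integrate $\eta_k$ against the values of a $K$-map on a $\Gamma'$-fundamental domain, extend $\Gamma'$-equivariantly, and evaluate at the identity. This gives nonnegative functions on $\Sigma$ with a fixed nonzero integral. By dominated convergence, they become almost $K$-invariant in $L^1(\Sigma)$ as $k\to\infty$ and then $n\to\infty$. Since $K$ has a fundamental domain, it is amenable by Reiter's condition.

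\begin{claim}
For each vertex $v$ of $T$, there is a unique $\Gamma_v$-map from all of $\Sigma$ to the vertices of $T'$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $Z\cong\Z$ be the center of $\Gamma_v$. The vertices and ends of $T'$ form a compact metrizable space $\overline{T'}$, in the topology generated by half-trees. By amenability there is a $Z$-map $\omega\mapsto\mu_\omega$ from $\Sigma$ to $\Prob(\overline{T'})$. Replace $\mu_\omega$ by an average of the $\mu_{g\omega}$, $g\in\Gamma_v$, with fixed positive weights. This is still a $Z$-map, and now the measure class of $\mu_\omega$ is $\Gamma_v$-invariant.

The set where $\mu_\omega$ is concentrated on at most two ends is null, by (ii) applied to the uniform measure on those ends. Therefore the median of three independent $\mu_\omega$-random points is a vertex with positive probability. Let $P_\omega\neq\varnothing$ be the set of vertices that occur with positive probability. It depends only on the measure class, so $\omega\mapsto P_\omega$ is a $\Gamma_v$-map.

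Where $P_\omega$ has diameter at least $3$, condition two independent medians to be vertices at distance at least $3$. Since $\Gamma'$ acts freely on such pairs, (i) applied to $Z$ shows that this happens on a null set. So $P_\omega$ is bounded, and its center is a vertex or an edge. By (ii), it is a vertex. Finally, two $\Gamma_v$-maps that disagree would determine the first edge of the geodesic between their values, again contradicting (ii).
\end{proof}

Write $f_\omega(v)$ for this map. By uniqueness, $f_{\gamma\gamma'\omega}(\gamma v)=\gamma'f_\omega(v)$. Define $f'_\omega$ from the vertices of $T'$ to those of $T$ symmetrically. The map $\omega\mapsto f'_\omega(f_\omega(v))$ is $\Gamma'$-invariant and $\Gamma_v$-equivariant. Since $\Gamma'\bs\Sigma$ has finite measure, its values have finite $\Gamma_v$-orbits, and so equal $v$. By symmetry, $f_\omega$ and $f'_\omega$ are inverse bijections.

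Two vertices are at distance at most $2$ exactly when their common stabilizer is infinite. By (i), $f_\omega$ and its inverse preserve this relation. The maximal sets of diameter at most $2$ are the balls of radius $1$, and two distinct vertices are adjacent exactly when they lie together in two such balls. So $f_\omega$ is an isomorphism of trees. By ergodicity, it either almost surely preserves the two types of vertices or almost surely exchanges them. Twisting the action of $\Gamma'$ by $s_i\mapsto s_{3-i}$ if needed, we may assume it preserves them.

For $i=1,2$, let $\Sigma_i=\{\omega:f_\omega(v_i)=v'_i\}$, and let $\Sigma_0=\Sigma_1\cap\Sigma_2$. Each $\Sigma_i$ is $V_i\times V'_i$-invariant. The translates of $\Sigma_i$ by $\Gamma/V_i$ partition $\Sigma$, as do its translates by $\Gamma'/V'_i$. Thus $\Sigma_i$ is a coupling of $V_i$ and $V'_i$, with
\[
m(V_i\bs\Sigma_i)=m(\Gamma\bs\Sigma),\qquad m(V'_i\bs\Sigma_i)=m(\Gamma'\bs\Sigma).
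\]
Apply Lemma \ref{lem:radical} and Remark \ref{rem:quotient} to $\Sigma_1$, with $A=Z_1$ and $A'=Z'_1$. Both quotients are $\mathbf{F}_2$, and every self-coupling of $\mathbf{F}_2$ has index $1$ by Gaboriau's proportionality theorem \cite{Gaboriau}. Using this on each set $\{d\nu/d\nu'\leq n\}$, we get
\[
\nu\{\psi=e\}=\nu\{\varphi=e\}=m(\Gamma\bs\Sigma).
\]
Let $R$ be a transversal for the left action of $Z'_2$ on $V'_1/Z'_1$, and put $E=\Sigma_0\cap\psi^{-1}(R)$. This is a $Z_1\times Z'_1$-invariant fundamental domain for $Z'_2$ in $\Sigma_0$. The translates of $\Sigma_0$ by $V'_1/V'_0$ partition $\Sigma_1$, and hence so do the translates of $E$ by $V'_1/Z'_1$. Therefore
\[
m\big((Z_1\times Z'_2)\bs\Sigma_0\big)=\nu(E)=\nu\{\psi=e\}=m(\Gamma\bs\Sigma).
\]
Now exchange $\Gamma$ with $\Gamma'$ and the subscript $1$ with $2$. The left side is unchanged, so it also equals $m(\Gamma'\bs\Sigma)$.
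\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Assume (3). Then (1) follows from Theorem \ref{thm:infinite} if $B$ and $C$ are infinite, and from Lemma \ref{lem:dictionary} if they are finite. Clearly (1) implies (2). Assume (2); to prove (3) we may suppose that $B$ is finite. Then $C$ is amenable, since $C\times\Z$ is measure equivalent to $B\times\Z$. By Theorem \ref{thm:necessary}, $|C|=|B|^\alpha$, where $\alpha$ is the index of an ergodic self-coupling of $\Gamma_0$. By Proposition \ref{prop:index}, $\alpha=1$.
\end{proof}

\begin{remark}
The assumption on $\beta_1^{(2)}$ cannot be dropped from Theorem \ref{thm:classification}, since $\mathbf{C}_2\wr\mathbf{F}_2$ and $\mathbf{C}_3\wr\mathbf{F}_2$ are orbit equivalent \cite{TW}. Granting \cite{OAI2}, neither can the co-amenable free subgroup. That preprint gives a finitely presented torsion-free group $\Delta$ whose group algebra over the field with two elements is not directly finite. Replace $\langle s_0\rangle$ by $\Delta$ to form
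\[
\Gamma=\big(Z_1\times(\Delta*Z_2)\big)*_{V_0}V_2 .
\]
This group is finitely presented and torsion-free, and it is acylindrically hyperbolic for the same reason as $\Gamma_0$. It has $\beta_1^{(2)}=0$, being an amalgam of two products of infinite groups over an infinite subgroup. Yet all the groups $\mathbf{C}_n\wr\Gamma$, $n\geq2$, are orbit equivalent by Theorem \ref{thm:kaplansky}.
\end{remark}

\end{document}
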